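# Virtual classes for principal bundles on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple algebraic group $G$ and every complex smooth projective surface, we construct a quasi-smooth compactification of the moduli stack of slope-stable principal $G$-bundles. This gives virtual fundamental classes and virtual structure sheaves in all types, including the exceptional ones. The resulting cohomological and K-theoretic invariants are deformation invariant. When $p_g>0$, they are independent of the polarization and of all auxiliary choices.

## 1 Introduction

**1.1.** To count bundles on a smooth projective surface $X$, one needs a compactification of their moduli space that is quasi-smooth, and so carries a virtual fundamental class [BF]. For vector bundles, torsion-free sheaves provide one, and they underlie Mochizuki's algebraic theory of Donaldson invariants [Mo]. Twisted sheaves do the same for $\mathrm{PGL}_r$; see [vB+].

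For a general simple group $G$, there are the moduli spaces of *principal $\rho$-sheaves* of Gómez and Sols [GS], Schmitt [Sc], and Gómez, Herrero and Zamora [GHZ]. There is also Balaji's Donaldson–Uhlenbeck compactification [Ba]. As far as we know, no virtual class has been constructed on these spaces for general $G$. The difficulty is at the boundary, where the tensors defining the $G$-structure acquire local obstructions.

Bu [Bu] constructed proper moduli spaces of orthosymplectic complexes, in any dimension, as candidate compactifications for $\mathrm O_n$ and $\mathrm{Sp}_{2n}$. That construction uses derived duality, and so is particular to these groups. Here we construct, on surfaces, a quasi-smooth compactification for every simple group.

**1.2.** The main result is Theorem 3.1. It gives a quasi-smooth derived stack $\widetilde{\mathcal M}$ which is projective over the stack of $\rho$-sheaves, and which is the usual derived stack of $G$-bundles over the locally free locus. It has the expected virtual dimension and is compatible with deformations of $X$. There is no condition on $X$, on the second Chern class, or on the isogeny type of $G$. For $\mathrm{SL}_r$ it recovers torsion-free sheaves.

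In §4 we deduce that $\widetilde{\mathcal M}$ has an open substack with a projective good moduli space, containing all slope-stable bundles of given second Chern class. We then define cohomological and K-theoretic invariants, allowing strictly semistable objects. Theorem 4.6 shows that they are deformation invariant, and that for $p_g>0$ they depend neither on the polarization nor on $\rho$.

**1.3.** The idea is to resolve the singularities of the moduli stack caused by the singular points of the sheaves, while keeping the global obstruction space $H^2(\operatorname{ad}P)$. Where this space vanishes, we apply functorial resolution of singularities. Any $\rho$-sheaf can be brought into this situation by a Hecke modification on a blow-up of $X$, away from its singular points. We transport the resolution back along the Hecke correspondence. The key step, Lemma 3.5, makes the results for different modifications compatible.

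Several ingredients have precedents. Removing obstructions by elementary modifications is classical; see [OG]. Morgan and Mrowka [MM] used blow-ups to reach small $c_2$ in gauge theory. Encoding a modification as a bundle on a quotient stack follows [AHH]. Our use of flags and master spaces, and the reason wall-crossing vanishes for $p_g>0$, follow Thaddeus [Th] and Mochizuki [Mo]; see also [BK]. A different modification of the boundary, for rank two vector bundles, is studied in [MTT].

**1.4.** We do not evaluate the invariants, or compare them with gauge theory or with orthosymplectic complexes. It would be interesting to do so, and in particular to know whether Seiberg–Witten invariants determine them for the exceptional groups.

**1.5. Conventions.** We work over $\mathbb C$. The group $G$ is connected, with simple Lie algebra $\mathfrak g$ and dual Coxeter number $h^\vee$. We let $X\to B$ be a smooth projective family of connected surfaces over a smooth quasi-projective variety. The main case is that of a point $B$.

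Derived stacks are étale hypersheaves as in [TV], and $t_0$ denotes truncation. A derived Artin stack is *quasi-smooth* if it is locally of finite presentation and its cotangent complex has Tor-amplitude $\geq-1$. Chow groups have rational coefficients.

We fix a tuple $\rho=(V_1,\dots,V_m)$ of non-trivial representations whose sum $V$ is faithful. We write $\mathrm{GL}(V)$ for $\prod_j\mathrm{GL}(V_j)$, and sheaves associated with $V$ are graded accordingly, $F=\bigoplus_jF_j$. Define the Dynkin indices by $\operatorname{tr}_{V_j}(xy)=d_j\,(x,y)$, normalized so that $\mathfrak g$ has index $2h^\vee$. A $G$-bundle $P$ on a surface has an *instanton number* $k\in\mathbb Q$, with $c_2(V_j(P))=d_jk$.

## 2 Hecke modifications

In this section, we show how to remove the global obstructions of a $\rho$-sheaf without changing its singularities.

**2.1. Principal $\rho$-sheaves.** Let $S\to B$ be a derived affine scheme. A *$\rho$-sheaf* on $X_S$ consists of:

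- a perfect complex $F=\bigoplus F_j$ whose geometric fibres are torsion-free sheaves of ranks $\dim V_j$;
- a reduction $P$ of its structure group to $G$ over the open set $U$ where $F$ is a vector bundle.

The complement of $U$, the *singular locus*, is finite over $S$. These objects form a derived stack $\mathcal M$, which contains the derived stack $\mathrm{Bun}_G$ as an open substack. We do not claim that $\mathcal M$ is algebraic.

Its truncation $\mathcal S=t_0\mathcal M$ is the algebraic stack of [GHZ], and is affine and of finite type over the stack of torsion-free sheaves. We recall the argument, which we will use again. Embed the affine variety $\mathrm{GL}(V)/G$ as a closed orbit $\Omega$ in a representation $\mathbb W$. Then $P$ is a section $\sigma$ of $\mathbb W(F)|_U$ with values in $\Omega$. Let $\mathcal G$ be a coherent extension of $\mathbb W(F)|_U^\vee$. By Hartogs' theorem, sections of $\mathbb W(F)$ over $U_{S'}$ are homomorphisms $\mathcal G_{S'}\to\mathcal O_{X_{S'}}$. These are represented by a linear scheme over $S$ [EGA, 7.7.8], and taking values in $\Omega$ is a closed condition.

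For a classical family, let $\mathfrak a\subset\mathcal End(F)$ be the coherent sheaf of endomorphisms lying in $\operatorname{ad}P$ over $U$. It is the sheaf of infinitesimal automorphisms.

**2.2. A stack containing $X$ and its blow-up.** For a point $x\in X$ with ideal $\mathfrak m$, put
$$\mathfrak D=\Big[\operatorname{Spec}_X\Big(\bigoplus_{i\in\mathbb Z}\mathfrak m^iu^{-i}\Big)\Big/\mathbb G_m\Big],\qquad \mathfrak m^i=\mathcal O_X\ \text{ for } i\le0 .$$
In étale coordinates $x_1,x_2$, this is $[\operatorname{Spec}\mathbb C[a_1,a_2,u]/\mathbb G_m]$, with weights $(1,1,-1)$ and $x_i=a_iu$. Its good moduli space is $X$. The open substack $\{u\ne0\}$ is $X$. The complement of $Z=\{a_1=a_2=0\}$ is the blow-up $\widehat X$ at $x$.

The line bundle $\mathcal O(i)$ has direct image $\mathfrak m^i$, and $K_{\widehat X}=K_X\otimes\mathcal O(-1)$. Counting monomials gives
$$\dim H^1_{\{u=0\}}(\mathcal O(i))=\binom{i+1}2,\qquad \dim H^2_Z(\mathcal O(-i))=\binom i2\qquad(i>0).\tag{2.2.1}$$
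All other local cohomology groups of these line bundles with these supports vanish.

The *type* of a $G$-bundle on $\mathfrak D$ is the conjugacy class of the cocharacter by which the stabilizer of the origin acts. Let $\lambda$ be the sum of the positive coroots, with weight decomposition $\mathfrak g=\bigoplus\mathfrak g_i$. Then $\mathfrak g_1=0$, and $\mathfrak b=\bigoplus_{i\le0}\mathfrak g_i$ is a Borel subalgebra. For a bundle of type $\lambda$, lifting a homogeneous basis from the origin gives
$$\operatorname{ad}P\simeq\bigoplus_i\mathfrak g_i\otimes\mathcal O(i)$$
over a neighbourhood of $x$. The same holds for every representation, and locally in families.

Let $Y$ be obtained from $X$ by marking finitely many distinct points, and inserting either $\mathfrak D$ or $\widehat X$ at each. Define $\mathcal M(Y)$ as in §2.1, requiring that $F$ be a vector bundle over the marked points, and that $P$ have type $\lambda$ on each $\mathfrak D$. The marked points may vary in a smooth family.

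**2.3. Lemma.** *Suppose that $Y$ contains $\mathfrak D$ at $x$. Let $Y^-,Y^+\subset Y$ be obtained by replacing this $\mathfrak D$ by $X$ and by $\widehat X$ respectively, with $x$ unmarked in $Y^-$.*

*(i) The restriction $p\colon\mathcal M(Y)\to\mathcal M(Y^-)$ is representable and smooth, of relative dimension $\sum_{i>0}\binom{i+1}2\dim\mathfrak g_i$. In particular, $t_0\mathcal M(Y)$ is algebraic and locally of finite type.*

*(ii) The base change of $q\colon\mathcal M(Y)\to\mathcal M(Y^+)$ to a scheme of finite type is a derived algebraic space. Its relative tangent complex is $N[-1]$, where $N=\mathrm R\Gamma_Z(\operatorname{ad}P)[2]$ is a vector bundle of rank $\sum_{i>0}\binom i2\dim\mathfrak g_i$. Thus it is étale locally the derived zero locus of $\operatorname{rank}N$ functions.*

*Proof.* (i) It suffices to consider a family which is locally free at $x$. Étale locally on the base, $P$ is trivial on an étale neighbourhood of $x$, which we may also regard as an étale neighbourhood of a point of $\mathbb P^2$. By étale excision, the fibre of $p$ is a base change of the fibre over the trivial bundle of
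$$\mathrm{Bun}_G(\mathfrak D_{\mathbb P^2})_\lambda\longrightarrow\mathrm{Bun}_G(\mathbb P^2).$$
These are derived Artin stacks by [HP, Theorem 5.1.1], since $\mathfrak D_{\mathbb P^2}$ is a quotient stack with a projective good moduli space. The relative tangent complex is $\mathrm R\Gamma_{\{u=0\}}(\operatorname{ad}P)[1]$, a vector bundle of the stated rank by (2.2.1). Applying this at each $\mathfrak D$ reduces the last assertion to §2.1.

(ii) The fibre parametrizes extensions of a given $G$-bundle across $Z$, so it is a fibre of a restriction map between mapping stacks into $\mathrm BG$. Hence it is nilcomplete and infinitesimally cohesive, with relative tangent complex $\mathrm R\Gamma_Z(\operatorname{ad}P)[1]=N[-1]$. Its truncation is algebraic and locally of finite type by (i). Lurie's representability criterion [TV, Theorem C.0.9] now applies. The resulting morphism is representable and unramified, hence étale locally a closed immersion. It is quasi-smooth with normal bundle $N$, which gives the local description. ∎

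**2.4. Unobstructed $\rho$-sheaves.** For a $\rho$-sheaf on $Y$ over an algebraically closed field, $\operatorname{ad}P$ extends uniquely to a vector bundle on $Y$. We call the $\rho$-sheaf *unobstructed* if $H^2(Y,\operatorname{ad}P)=0$.

The good moduli space of $Y$ is a projective surface, so coherent cohomology vanishes above degree $2$. Moreover, $H^2$ is unaffected by changing a sheaf at finitely many non-stacky points. Therefore, for a family over a noetherian ring $R$, the module $H^2(Y_R,\mathfrak a)$ is finite, with fibres $H^2(Y,\operatorname{ad}P)$. In particular, being unobstructed is an open condition.

By (2.2.1), we have $H^2(Y,\operatorname{ad}P)=H^2(Y^-,\operatorname{ad}P)$, and there is an exact sequence
$$N\longrightarrow H^2(Y,\operatorname{ad}P)\longrightarrow H^2(Y^+,\operatorname{ad}P)\longrightarrow0.\tag{2.4.1}$$
So $p$ and $q$ preserve unobstructedness. Unobstructed *bundles* form a smooth, hence classical, open substack of $\mathcal M(Y)$.

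**2.5. Lemma.** *Take a $\rho$-sheaf on a geometric fibre of $X$, and $n\ge h^0(\operatorname{ad}P\otimes K_X)$. There are $n$ distinct points, avoiding any given finite set, and an extension of type $\lambda$ at each, such that the restriction to the blow-up at these points is unobstructed.*

*Proof.* A trivialization of $P$ near $x$ gives an extension, by gluing in the bundle induced from $\mathcal O(1)$ by $\lambda$. By Serre duality, $H^2$ on the blow-up is dual to the space of those $\psi\in H^0(X,\operatorname{ad}P\otimes K_X)$ whose $\mathfrak g_i$-component lies in $\mathfrak m^{i-1}$ at each chosen point. As $\mathfrak g_1=0$, this forces $\psi(x)\in\mathfrak b$.

Suppose that some $\psi\neq0$ survives the choices made so far. Choose the next point with $\psi(x)\ne0$, and a trivialization with $\psi(x)\notin\mathfrak b$. This is possible because the Borel subalgebras have zero intersection. Each point thus lowers the dimension, until it is zero. ∎

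## 3 Virtual resolutions

This section proves the following theorem.

**3.1. Theorem.** *There is a morphism of derived stacks $\widetilde{\mathcal M}\to\mathcal M$ with the following properties.*

*(i) $\widetilde{\mathcal M}$ is a quasi-smooth derived Artin stack, and the morphism is an equivalence over $\mathrm{Bun}_G$.*

*(ii) The morphism $t_0\widetilde{\mathcal M}\to\mathcal S$ is representable, and projective over each quasi-compact open substack.*

*(iii) $\widetilde{\mathcal M}$ is a disjoint union of stacks $\widetilde{\mathcal M}_k$, on which $c_2(F_j)=d_jk$ for all $j$. The virtual dimension of $\widetilde{\mathcal M}_k$ over $B$ is*
$$2h^\vee k-\dim G\cdot\chi(\mathcal O_X).$$

*(iv) The derived fibre of $\widetilde{\mathcal M}$ over a closed point $b\in B$ is the stack constructed from $X_b$.*

The construction involves no choice other than that of a resolution algorithm, which we now fix.

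**3.2. Functorial resolution.** By Temkin [Te, Theorem 1.2.1], every reduced noetherian quasi-excellent $\mathbb Q$-scheme has a resolution by a sequence of blow-ups, which is an isomorphism over the regular locus. The sequence commutes with regular morphisms, up to omitting empty blow-ups. By descent, this also resolves reduced algebraic stacks locally of finite type.

Call two blow-ups, in the sequences for two schemes, *simultaneous* if they occur at the same step for the disjoint union. Triple unions show that this is an equivalence relation. For an equivalence class $s$, let $\mathcal L_s$ be the invertible ideal on the resolution generated by the centre of class $s$, or the unit ideal if there is none. These ideals commute with regular morphisms. Over a quasi-compact scheme, a suitable product of them is relatively ample.

**3.3. Charts.** A *block of size $n$* is an ordered $n$-tuple of points in a fibre of $X\to B$. For a finite set $I$ of positive integers, let $\mathrm{Conf}_I\to B$ parametrize one block of size $n$ for each $n\in I$, with all points distinct.

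For $A\subset I$, form $Y_{A,I}\to\mathrm{Conf}_I$ by blowing up the blocks in $A$ and inserting $\mathfrak D$ at the points of the other blocks. Put $\mathcal M_{A,I}=\mathcal M(Y_{A,I})$, so that $\mathcal M_{\varnothing,\varnothing}=\mathcal M$. Restriction to open substacks gives a coherent diagram of morphisms
$$\mathcal M_{A,I}\longrightarrow\mathcal M_{A',I'}\qquad(A\subset A'\subset I'\subset I).$$
Let $\mathsf P$ be the poset of pairs $(A,I)$ with $A\ne\varnothing$, with these arrows. For $(A,I)\in\mathsf P$, define:

- $\mathcal M^\circ_{A,I}\subset\mathcal M_{A,I}$, the unobstructed locus, and its truncation $\mathcal T_{A,I}$;
- $\widetilde{\mathcal T}_{A,I}$, the functorial resolution of the reduced closure in $\mathcal T_{A,I}$ of the locus of bundles;
- $\mathcal U_I\subset\mathcal M_{\varnothing,I}$, the open substack where the restriction to $Y_{\{n\},I}$ is unobstructed for every $n\in I$.

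By §2.4, $\mathcal U_I$ maps to $\mathcal M^\circ_{A,I}$. Our charts are the derived fibre products
$$\mathcal V_{A,I}=\mathcal U_I\times_{\mathcal M_{A,I}}\widetilde{\mathcal T}_{A,I}.$$
By Lemma 2.3(ii), $\mathcal V_{A,I}$ is quasi-smooth over the smooth stack $\widetilde{\mathcal T}_{A,I}$, so it is a quasi-smooth derived Artin stack.

*Proof of Theorem 3.1.* We first show that
$$\operatorname*{colim}_{(A,I)\in\mathsf P}\mathcal U_I\simeq\mathcal M.\tag{3.3.1}$$
The projection from $\mathsf P$ to the poset of non-empty sets $I$ is cofinal. Indeed, the pairs with $I\subset I_0$ form a contractible poset, by the zigzag $(A,I)\leftarrow(A,I_0)\to(I_0,I_0)$. So we may take the colimit over $I$.

We check (3.3.1) on stalks. Fix a morphism $S\to\mathcal M$ from a derived affine scheme, and a geometric point of $S$. Let $K_n$ be the space of germs there of lifts to $\mathcal U_{\{n\}}$. The stack $\mathcal U_I$ is the open part of the fibre product of the $\mathcal U_{\{n\}}$ over $\mathcal M$ where the blocks are disjoint. Hence the stalk of the colimit is the part of the join of all the $K_n$ formed by simplices whose blocks are disjoint at the geometric point.

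A map from a sphere to this space involves finitely many components of finitely many $K_n$. By Lemma 2.5 and the smoothness of $p$, for large $n'$ there is an element of $K_{n'}$ whose block is disjoint from all those involved. It cones off the sphere. The stalk is therefore contractible, which proves (3.3.1).

By Lemma 3.5 below, the transition maps lift to the stacks $\widetilde{\mathcal T}_{A,I}$. The lifts are unique, hence coherent, because bundles are dense in these stacks. The same lemma gives
$$\mathcal V_{A,I}\simeq\mathcal U_I\times_{\mathcal U_{I'}}\mathcal V_{A',I'}$$
for every arrow of $\mathsf P$. Define
$$\widetilde{\mathcal M}=\operatorname*{colim}_{\mathsf P}\mathcal V_{A,I}.$$
Descent in an $\infty$-topos [Lu, Theorem 6.1.3.9] and (3.3.1) give $\mathcal U_I\times_{\mathcal M}\widetilde{\mathcal M}\simeq\mathcal V_{A,I}$. The $\mathcal V_{A,I}$ thus form a smooth representable cover of $\widetilde{\mathcal M}$, which is therefore a quasi-smooth derived Artin stack. Over unobstructed bundles, $\widetilde{\mathcal T}_{A,I}\to\mathcal M_{A,I}$ is an equivalence. This proves (i).

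On charts, the morphism in (ii) is a base change of $\widetilde{\mathcal T}_{A,I}\to\mathcal T_{A,I}$, so it is representable and proper. The line bundles $\mathcal L_s$ descend to $\widetilde{\mathcal M}$ by Lemma 3.5. Over a quasi-compact open substack of $\mathcal S$, a product of finitely many of them is relatively ample. This proves (ii).

For (iii), take $A=I=\{n\}$, and put $\delta=\frac12(\lambda,\lambda)$. At each marked point, passing from $X$ to $\widehat X$ raises $c_2(F_j)$ by $\frac12\operatorname{tr}_{V_j}(\lambda^2)=d_j\delta$. Since bundles are dense in $\widetilde{\mathcal T}_{A,I}$, on that stack $c_2(F_j)=d_j\hat k$ for a locally constant $\hat k$. By Riemann–Roch, its dimension exceeds that of $\mathrm{Conf}_I$ by $2h^\vee\hat k-\dim G\cdot\chi(\mathcal O_X)$. Passing back through $q$ and $p$ lowers the virtual dimension, for each marked point, by
$$\sum_{i>0}\Big(\binom i2+\binom{i+1}2\Big)\dim\mathfrak g_i=\sum_{i>0}i^2\dim\mathfrak g_i=2h^\vee\delta .$$
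So (iii) holds with $k=\hat k-n\delta$.

Finally, (iv) follows from the last statement of Lemma 3.5, since colimits commute with base change. ∎

**3.4. Example.** Let $G=\mathrm{SL}_r$ with its standard representation. Let $\mathcal N(Y)$ be the usual derived stack of torsion-free sheaves with trivialized determinant, with the conditions of §2.2 at the marked points. It has the same truncation as $\mathcal M(Y)$.

Its obstruction space $\operatorname{Ext}^2(F,F)_0$ is a quotient of $H^2(\mathfrak a)$, so its unobstructed locus is smooth. Bundles are dense there, because the singularities of $F$ are locally smoothable and local deformations extend when $H^2(\mathfrak a)=0$. Hence $\widetilde{\mathcal T}_{A,I}=\mathcal T_{A,I}$ is open in $\mathcal N(Y_{A,I})$, and $\widetilde{\mathcal M}=\mathcal N(X)$.

**3.5. Lemma.** *For every arrow $(A,I)\to(A',I')$ of $\mathsf P$, there are canonical equivalences*
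$$\mathcal T_{A,I}\simeq\mathcal M^\circ_{A,I}\times_{\mathcal M_{A',I'}}\mathcal T_{A',I'},\qquad\widetilde{\mathcal T}_{A,I}\simeq\mathcal M^\circ_{A,I}\times_{\mathcal M_{A',I'}}\widetilde{\mathcal T}_{A',I'},$$
*and the second is compatible with the $\mathcal L_s$. Moreover, the derived fibre of $\widetilde{\mathcal T}_{A,I}$ over $b\in B$ is the corresponding stack for $X_b$.*

*Proof.* If $A=A'$, the transition map is smooth and preserves the singular locus, so the claim follows from §3.2. Factoring the arrow, we may therefore assume that $I=I'$. Write $Y=Y_{A,I}$ and $Y'=Y_{A',I}$. Let $Z=Y\setminus Y'$, and let $N$ be the sum of the corresponding normal bundles.

Choose a smooth affine chart $W\to\mathcal T_{A',I}$, and a closed point $w\in W$ with a lift to $\mathcal T_{A,I}$. After étale localization, the first fibre product is the derived zero locus $W_0\subset W$ of functions $\eta_1,\dots,\eta_c$, where $c=\operatorname{rank}N$.

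Let $R$ be the completed local ring of $W$ at $w$. Let $\Sigma\subset Y'_R$ be the singular locus, with its Fitting scheme structure, and put $J=\ker(R\to\Gamma(\mathcal O_\Sigma))$. The locus of bundles in $\operatorname{Spec}R$ is the complement of $V(J)$.

*Claim.* There are derivations $\xi_1,\dots,\xi_c$ of $R$ with $\xi_i(J)\subset J$ and $\xi_i(\eta_j)=\delta_{ij}$.

A class in $H^1(Y'_R,\mathfrak a)$ defines a locally trivial deformation of the family over $R[\epsilon]$. As $W$ is a smooth chart, this deformation is the pullback of the family along $1+\epsilon\xi\colon R\to R[\epsilon]$, for some derivation $\xi$. Local triviality implies that the singular scheme of the deformation is $\Sigma\times\operatorname{Spec}\mathbb C[\epsilon]$. The formation of $J$ commutes with flat base change, so $1+\epsilon\xi$ carries $J$ into $J[\epsilon]$. Thus $\xi(J)\subset J$.

Let $\mathfrak n\subset R$ be the maximal ideal, and put $\mathfrak a_0=\mathfrak a/\mathfrak n\mathfrak a$. By §2.4 and Nakayama's lemma, $H^2(Y'_R,\mathfrak a)=0$. Since $H^2$ is right exact and $\mathfrak n\mathfrak a$ is a quotient of a sum of copies of $\mathfrak a$, also $H^2(Y'_R,\mathfrak n\mathfrak a)=0$. Hence
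$$H^1(Y'_R,\mathfrak a)\longrightarrow H^1(Y'_w,\mathfrak a_0)$$
is surjective. No flatness of $\mathfrak a$ is needed here.

Extend $\mathfrak a_0$ across $Z$ by $\operatorname{ad}P$, using the chosen lift of $w$. In the exact sequence
$$H^1(Y'_w,\mathfrak a_0)\longrightarrow H^2_Z(Y_w,\operatorname{ad}P)=N_w\longrightarrow H^2(Y_w,\mathfrak a_0),$$
the last group vanishes because the lift is unobstructed. We can therefore choose $c$ classes in $H^1(Y'_R,\mathfrak a)$ mapping to a basis of $N_w$. Let $\xi_i$ be the corresponding derivations.

Suppose that a linear combination of the $\xi_i$ is tangent to $W_0$ at $w$. Then the corresponding first-order deformation extends across $Z$, so its image in $N_w$ is zero, and the combination is trivial. The matrix $(\xi_i(\eta_j))$ is thus invertible. Replacing the $\xi_i$ by $R$-linear combinations proves the claim.

We now use Zariski's argument [Za, Lemma 4]. The operator
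$$\sum_{i\ge0}\frac{(-\eta_1)^i}{i!}\,\xi_1^i$$
is a ring retraction of $R$ onto $R_1=\ker\xi_1$, with kernel $(\eta_1)$, and Taylor expansion gives $R=R_1[[\eta_1]]$. The Taylor coefficients of an element of $J$ lie in $J$, so $J$ is extended from $R_1$. The other derivations kill $\eta_1$, and so descend to $R/(\eta_1)\simeq R_1$. By induction,
$$R\simeq R_0[[\eta_1,\dots,\eta_c]],\qquad R_0=R/(\eta_1,\dots,\eta_c),$$
with $J$ extended from $R_0$.

In particular, the $\eta_i$ form a regular sequence, which gives the first equivalence. The reduced closure of the locus of bundles in $\operatorname{Spec}R$ is pulled back from that in $\operatorname{Spec}R_0$. The map $R_0\to R$ and the completion maps are regular. By §3.2, the resolution over $R$ and its ideals $\mathcal L_s$ are also pulled back from $R_0$. The derived zero locus of the $\eta_i$ on this resolution is therefore the resolution over $R_0$.

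This gives the second equivalence after completion at each $w$. Before completion, its two sides are canonically identified over the locus of bundles. The closure of the graph of this identification maps isomorphically to both sides, as this can be checked after completion.

For the last statement, let $W$ be a chart of $\mathcal T_{A,I}$, and let the $\eta_i$ be coordinates on $B$ at $b$. It suffices to prove the claim in this setting. Lift $\partial/\partial\eta_i$ to $\mathrm{Conf}_I$, obtaining a deformation of $Y_R$ over $R[\epsilon]$. Choose an affine open subscheme of $Y_R$ containing $\Sigma$ and avoiding the marked points. It is smooth over $R$, so its deformation is trivial, and we lift the $\rho$-sheaf trivially on it.

Away from $\Sigma$, lifts of $P$ exist locally and are locally isomorphic. The lifts that are locally isomorphic to the chosen one on our affine open therefore form a gerbe banded by $\mathfrak a$. Since $H^2(Y_R,\mathfrak a)=0$, there is a global such lift. Its singular scheme is a trivial deformation of $\Sigma$, so as before it gives the required derivation. ∎

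**3.6. Proposition.** *Let $B$ be a point. Let $\rho'$ be obtained by adding a representation $V'$ to $\rho$, and let $\widetilde{\mathcal M}'$ be the corresponding stack. Then $t_0\widetilde{\mathcal M}'\to\mathcal S$ is representable and proper.*

*Over any quasi-compact open substack of $\mathcal S$, the virtual structure sheaves of $\widetilde{\mathcal M}$ and $\widetilde{\mathcal M}'$ have the same direct image in $G_0$, and their virtual classes have the same direct image in the Chow group. These direct images are also independent of the resolution algorithm.*

*Proof.* Consider a family of $\rho'$-sheaves over a discrete valuation ring whose generic fibre is a bundle. By Hartogs' theorem, $P$ extends over the locally free locus of $F$. The new summand $F'$ has depth at least $2$ along the singular locus, so it is the direct image of $V'(P)$ from there. Conversely, given $F$, this direct image is reflexive, hence flat with torsion-free special fibre.

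It follows that on the closure of the locus of bundles in $\mathcal T'_{A,I}$, the sheaf $F'$ is locally free wherever $F$ is. It also follows that the representable map from this closure to the corresponding closure in $\mathcal T_{A,I}$ satisfies the valuative criterion for properness. The map is of finite type, since locally $F'$ has bounded colength in a bounded family of reflexive sheaves. Thus $\widetilde{\mathcal T}'_{A,I}$ and $\widetilde{\mathcal T}_{A,I}$ are two resolutions of the same stack.

By Lemma 3.5, the stacks $\mathcal U_I\times_{\mathcal M_{A,I}}\mathcal T_{A,I}$ glue to a derived Artin stack $\mathcal M^\flat$ with truncation $\mathcal S$. Both $\widetilde{\mathcal M}$ and $\widetilde{\mathcal M}'$ are proper over $\mathcal M^\flat$. On charts, they are the base changes of the two resolutions.

The derived direct images of the structure sheaves of two resolutions are canonically isomorphic, by pullback to any smooth model dominating both. These isomorphisms commute with the transition maps, because the latter send bundles to bundles and so lift to suitably chosen dominating models. Pull the isomorphisms back to the charts of $\mathcal M^\flat$ and take cohomology sheaves. The resulting isomorphisms of coherent sheaves descend to $\mathcal S$. Taking alternating sums gives the equality in $G_0$.

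The quasi-compact open substacks of $\mathcal S$ are quotient stacks. The equivariant Riemann–Roch map commutes with proper direct images, and sends a virtual structure sheaf to the virtual class plus terms of lower dimension [RS, Kh]. This gives the equality in the Chow group. The same proof compares two resolution algorithms. ∎

## 4 Virtual invariants

In this section, we impose stability and integrate over the stacks of Theorem 3.1. Fix $k$, and let $\mathcal S_k\subset\mathcal S$ be the locus where $c_2(F_j)=d_jk$ for all $j$.

**4.1. Complexes with a $G$-structure.** Let $H$ be a relatively ample divisor. Let $\mathcal C(H)$ be the stack of complexes $E=\bigoplus E_j$ such that:

- $E_j$ has rank $\dim V_j$, degree zero and $\operatorname{ch}_2(E_j)=-d_jk$;
- $\mathcal H^0(E)$ is torsion-free and slope-semistable;
- $\mathcal H^1(E)$ has finite length, and there is no other cohomology.

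The $E_j$ are the Bridgeland semistable objects on the vertical wall [Ta]. So $\mathcal C(H)$ is of finite type, with a good moduli space proper over $B$, by [B+, Theorems 1.3 and 1.4]. This space is projective when $B$ is a point, by [Ta, Theorem 1.1].

Let $\mathcal C_G(H)$ parametrize such $E$ with a $G$-reduction over the locus where $E$ is a vector bundle. By the argument of §2.1, it is affine and of finite type over $\mathcal C(H)$.

A *filtration* is a morphism from $[\mathbb A^1/\mathbb G_m]$. In $\mathcal C(H)$, it is a decreasing $\mathbb Z$-filtration $E^{\ge w}$ in the abelian category of semistable objects of this phase [AHH, §7]. It lifts to $\mathcal C_G(H)$ when $\sigma$ has non-negative weights. We choose signs so that filtrations of positive weight destabilize.

**4.2. Relative GIT.** Let $\mathcal A$ be a stack of finite type with affine diagonal and a good moduli space. Let $\mathcal Y\to\mathcal A$ be projective, with a relatively ample rational line bundle $L$. If $\mathcal Y=\mathcal A$, any $L$ is allowed. Write $\mathcal Y^L$ for the semistable locus.

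Étale locally over its good moduli space, $\mathcal A$ is a reductive quotient of an affine scheme [AHR]. Classical GIT [Re, Th] therefore gives the following.

(a) $\mathcal Y^L$ is open, and has a good moduli space projective over that of $\mathcal A$.

(b) If $\mathcal Y'\to\mathcal Y$ is projective and $L'$ is relatively ample, then $(\mathcal Y')^{L+\epsilon L'}=(\mathcal Y'|_{\mathcal Y^L})^{L'}$ for small $\epsilon>0$.

(c) Along a segment of linearizations, $\mathcal Y^L$ changes only at finitely many rational points.

**4.3. Proposition.** *The stack $\mathcal C_G(H)$ has a good moduli space, projective over that of $\mathcal C(H)$.*

*Proof.* Let $\overline\Omega\subset\mathbb W\oplus\mathbb C$ be the cone over the projective closure of $\Omega$. Let $\mathcal Y$ parametrize $E\in\mathcal C(H)$ with a non-zero pair $(\sigma,z)$ taking values in $\overline\Omega$, up to scale. By §2.1, it is projective over $\mathcal C(H)$. The locus $z\ne0$ is $\mathcal C_G(H)$, and is semistable for $\mathcal O(1)$. By §4.2(a), it suffices to show that the points with $z=0$ are unstable.

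We use the argument of Ramanan and Ramanathan [RR]. Invariant polynomials are constant on $\Omega$, so when $z=0$ the section $\sigma$ lies in the null cone. Kempf's optimal flag at the generic point gives a filtration of $\mathcal H^0(E)$ by saturated subsheaves, for which $\sigma$ has strictly positive weights. The lowest component of $\sigma$ is semistable for the subgroup of the Levi orthogonal to the optimal cocharacter. An invariant polynomial then gives a non-zero section of a positive power of $\bigotimes_w\det(\operatorname{gr}_w)^w$. Hence
$$0\le\sum_ww\deg\operatorname{gr}_w=\sum_w\deg\mathcal H^0(E)^{\ge w}.$$
Each term on the right is non-positive by semistability, so all vanish. We thus have a filtration in $\mathcal C(H)$ along which $\sigma$ tends to zero. It destabilizes $(\sigma,0)$. ∎

**4.4. Stability.** Let $\ell_j$, and $\ell_D$ for a divisor $D$, be the determinant line bundles on $\mathcal C_G(H)$ whose weights on a filtration are
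$$\sum_ww\,\chi(\operatorname{gr}_wE_j)\qquad\text{and}\qquad\sum_ww\,c_1(\operatorname{gr}_wE)\cdot D .$$
We make two observations.

(α) If $E_j$ is not a sheaf, give $\mathcal H^1(E_j)[-1]$ weight $-1$ and everything else weight $0$. This filtration has positive weight for $\ell_j$, and weight zero for $\ell_D$ and the other $\ell_i$.

(β) A generically trivial filtration of a sheaf $E_j$ has non-positive weight for $\ell_j$. Indeed, $E_j$ has no quotient $Q[-1]$ with $Q\neq0$ of finite length, so all graded pieces of rank zero have $w>0$.

By (α), the semistable locus for $\sum t_j\ell_j+\ell_D$, with all $t_j>0$, is an open substack of $\mathcal S_k$. Put
$$\ell=\sum_j\ell_j,\qquad\mathcal S^{\mathrm{ss}}=\mathcal C_G(H)^\ell .$$
This is a Gieseker-type condition, as in [Sc, GHZ]. The stack $\mathcal S^{\mathrm{ss}}$ has a good moduli space proper over $B$. By (β), it contains all slope-stable $G$-bundles of instanton number $k$, since their filtrations are generically trivial.

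These bundles have no non-trivial filtrations in $\mathcal S^{\mathrm{ss}}$. When $B$ is a point, Theorem 3.1(ii) and §4.2(a) therefore give *a quasi-smooth open substack of $\widetilde{\mathcal M}_k$ which contains all slope-stable $G$-bundles of instanton number $k$ and has a projective good moduli space.*

**4.5. Invariants.** For $\nu\gg0$, the spaces $H^0(F(\nu H))$ form a vector bundle on $\mathcal S^{\mathrm{ss}}$ on which stabilizers act faithfully. Let $\mathcal F$ be its bundle of complete flags. We also allow products of several such flag bundles. Let $L$ be a relatively ample rational combination of the tautological line bundles on $\mathcal F$ and the line bundles of §4.4. Call $L$ *generic* if $\mathcal F^L$ has finite stabilizers.

Generic $L$ exist. Stabilizers in $\mathcal F$ are subgroups of a Borel subgroup, so their maximal tori embed in the diagonal torus. Since $\mathcal F$ is of finite type, only finitely many such tori occur, up to the characters by which they act on our line bundles. Avoiding finitely many hyperplanes, we can make $L$ non-trivial on each non-trivial one. At a closed point of $\mathcal F^L$, the stabilizer is reductive, so its identity component is a torus. Semistability makes $L$ trivial on this torus, so the stabilizer is finite.

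For generic $L$, let $\widetilde{\mathcal F}^L$ be the preimage of $\mathcal F^L$ in the corresponding flag bundle over $\widetilde{\mathcal M}$. It is a quasi-smooth Deligne–Mumford stack, proper over $B$. Let $\alpha\in H^*(\mathcal S_k;\mathbb Q)$, and let $\kappa$ be a perfect complex on $\mathcal S_k$. On each fibre over $B$, define
$$\langle\alpha\rangle=\frac1e\int_{[\widetilde{\mathcal F}^L]^{\mathrm{vir}}}\alpha\cup c_{\mathrm{top}}(T_{\mathcal F/\mathcal S}),\qquad\langle\kappa\rangle_K=\chi\big(\widetilde{\mathcal F}^L,\mathcal O^{\mathrm{vir}}\otimes\kappa\big),$$
where $e$ is the Euler characteristic of the flag variety. If $\mathcal S^{\mathrm{ss}}$ has finite stabilizers, these are simply the virtual integral and the virtual Euler characteristic over $\widetilde{\mathcal M}|_{\mathcal S^{\mathrm{ss}}}$.

Slant products of $\operatorname{ch}(F_j)$ with $H_*(X)$ give the Donaldson and descendent insertions. Determinant line bundles give the Verlinde insertions.

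**4.6. Theorem.** *(i) For fixed $H$, $\mathcal F$ and generic $L$ over $B$, the numbers $\langle\alpha\rangle$ and $\langle\kappa\rangle_K$ are the same for all fibres.*

*(ii) Let $B$ be a point and suppose that $p_g(X)>0$. Then these numbers are independent of $\mathcal F$, $L$, $H$ and the resolution algorithm. They are unchanged if a representation is added to $\rho$ and the insertions are pulled back.*

In particular, include the adjoint representation in $\rho$, and form the insertions from that summand. For $p_g>0$, the resulting invariants depend only on $G$, $k$, the insertions and the projective deformation class of $X$.

*Proof.* Part (i) follows from Theorem 3.1(iv) and the deformation invariance of virtual classes and virtual structure sheaves in proper families.

For (ii), independence of the resolution algorithm is in Proposition 3.6. For the rest, note that §4.5 defines invariants for any open substack $\mathcal A\subset\mathcal S_k\cap\mathcal C_G(H)$ with a proper good moduli space.

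*Step 1: flags.* The invariants of $\mathcal A$ are independent of $L$ by Lemma 4.7 below. By §4.2(b), adding a further flag bundle with a small linearization replaces $\mathcal F^L$ by a flag bundle over it. This changes neither number. Comparing two flag bundles through their product gives independence of $\mathcal F$.

*Step 2: variation of GIT.* Let $\ell'$ be a combination of the line bundles of §4.4. By §4.2(b),
$$\mathcal F^{\ell'+\epsilon L}=(\mathcal F|_{\mathcal A^{\ell'}})^L ,$$
so $\mathcal A$ and $\mathcal A^{\ell'}$ have the same invariants. By §4.2(b) and (c), for fixed $H$, all the stacks $\mathcal C_G(H)^{\sum t_j\ell_j+\ell_D}$ with $t_j>0$ then have the same invariants.

*Step 3: the polarization.* Walls for slope stability are locally finite [HL, §4.C; MW]. So a segment in the ample cone is cut, at finitely many rational points, into open intervals on which $\mathcal C(H)$ is constant and is contained in its values at the endpoints. Let $H_0$ be an endpoint, let $H_+$ lie in the interval, and put $D=H_+-H_0$. We claim that
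$$\mathcal C_G(H_+)=\mathcal C_G(H_0)^{\ell_D}.$$
A filtration in $\mathcal C_G(H_0)$ has $\ell_D$-weight $\sum_w\deg_{H_+}E^{\ge w}$. This is non-positive for $H_+$-semistable objects.

Conversely, suppose that $E$ is not $H_+$-semistable. Take the Harder–Narasimhan filtration of $\mathcal H^0(E)$ for $H_0+\epsilon D$, with weights proportional to the slopes. For small $\epsilon$, its steps have $H_0$-degree zero. Tensor products preserve semistability, so the section $\sigma$ has non-negative weights. This is therefore a filtration in $\mathcal C_G(H_0)$, and its $\ell_D$-weight is positive. The claim follows.

Hence $\mathcal C_G(H_+)^\ell=\mathcal C_G(H_0)^{\ell_D+\epsilon\ell}$, and Step 2 gives independence of $H$.

*Step 4: the representation.* Add $V'$ to $\rho$. Write $E'$ for the new summand, $\ell'$ for its line bundle, and $\mathcal C'_G$ for the new stack. Slope-semistability of $V(P)$ implies that of $V'(P)$ [RR].

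Every filtration in $\mathcal C_G$ lifts to each point of $\mathcal C'_G$ above it. To see this, note that it induces a filtration of $V'(P)$ at the generic point. The sums $\sum w\deg\operatorname{gr}_w$ for $V$ and $V'$ are proportional, since the trace forms are. So the sum for $V'$ vanishes, and by semistability every saturated step in $\mathcal H^0(E')$ has degree zero.

Consequently $\mathcal A=(\mathcal C'_G)^\ell$ is the preimage of $\mathcal S^{\mathrm{ss}}$, and $(\mathcal F|_{\mathcal A})^L$ is the preimage of $\mathcal F^L$. Consider the linearizations $L+\tau\ell'$ on $\mathcal F|_{\mathcal A}$, for $\tau>0$ and sufficiently general $L$. By (α), their semistable loci consist of sheaves.

For small $\tau$, use §4.2(b). Filtrations in the preimage of $\mathcal F^L$ are generically trivial, because $\mathcal F^L$ has finite stabilizers. By (α) and (β), the semistable locus consists exactly of the $\rho'$-sheaves over $\mathcal F^L$. By Proposition 3.6, it computes the invariants for $\rho$.

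For large $\tau$, the semistable locus is a generic one over $\mathcal A^{\ell'}=(\mathcal C'_G)^{\ell+\epsilon\ell'}$. By Steps 1 and 2, it computes the invariants for $\rho'$. Lemma 4.7 identifies the two. ∎

**4.7. Lemma.** *Suppose that $p_g(X)>0$. Let $\mathcal A\subset\mathcal C_G(H)$ be an open substack with a proper good moduli space. Let $\mathcal F\to\mathcal A$ be a flag bundle as in §4.5, formed from a faithful subtuple of $\rho$ whose summands are sheaves on $\mathcal A$. Let $L_0,L_1$ be generic, and suppose that each remaining $\ell_j$ has positive coefficient in both, unless $E_j$ is always a sheaf. Then $L_0$ and $L_1$ give the same invariants.*

*Proof.* By (α), the semistable loci for $L_s=(1-s)L_0+sL_1$ consist of sheaves. Perturb the coefficients of the tautological line bundles, without changing $\mathcal F^{L_0}$ or $\mathcal F^{L_1}$. We can arrange that, on each of the finitely many non-trivial tori of §4.5, both $L_0$ and $L_1$ are non-trivial, and are linearly independent if the rank is at least $2$. Rescale them to be integral.

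Form Thaddeus' master space $\mathcal P=\mathbb P(L_0\oplus L_1)^{\mathcal O(1)}$. A point off the two sections is semistable exactly when its image lies in some $\mathcal F^{L_s}$. In that case $L_s$ is trivial on a maximal torus of the stabilizer of the image. This torus therefore has rank at most one, and if non-trivial it moves the fibre coordinate. So $\mathcal P$ is a proper Deligne–Mumford stack.

Its pullback $\widetilde{\mathcal P}$ over $\widetilde{\mathcal M}$ is proper and quasi-smooth, with a $\mathbb G_m$-action scaling the fibres. It is a quotient stack with projective coarse space, so perfect complexes on its fixed locus have global resolutions.

Apply virtual localization, in Chow groups [A+] and in K-theory [KS]. The equivariant integral is a polynomial, and the equivariant Euler characteristic is a Laurent polynomial. Take the residue at $0$ in the first case, and the difference of the constant terms of the expansions at $0$ and $\infty$ in the second. Both vanish. The sections $\widetilde{\mathcal F}^{L_0}$ and $\widetilde{\mathcal F}^{L_1}$ have normal line bundles of weights $1$ and $-1$, so they contribute the difference of the two invariants. It remains to show that every other fixed component $\mathcal Z$ contributes zero.

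On $\mathcal Z$, a finite cover of $\mathbb G_m$ acts non-trivially on the universal $\rho$-sheaf. Its derivative is a section $\xi$ of $\mathfrak a$ which is non-zero on each fibre. Choose $0\ne\omega\in H^0(K_X)$. The morphism $\widetilde{\mathcal M}\to\mathrm{Perf}(X)$ given by $F$ induces an invariant cosection
$$\mathrm{Ob}_{\widetilde{\mathcal P}}|_{\mathcal Z}=\mathrm{Ob}_{\widetilde{\mathcal M}}|_{\mathcal Z}\longrightarrow\operatorname{Ext}^2(F,F)\longrightarrow\mathcal O_{\mathcal Z},\qquad o\longmapsto\int_X\operatorname{tr}(\xi o)\,\omega .$$

We check that it is surjective. On a chart $\mathcal V_{\{n\},\{n\}}$, the normal bundle $N$ maps to the obstruction space. By naturality of tangent complexes, its further map to $\operatorname{Ext}^2(F,F)$ is
$$N=H^2_Z(\mathfrak a)\longrightarrow H^2(X,\mathfrak a)\longrightarrow\operatorname{Ext}^2(F,F).$$
The first arrow is surjective by (2.4.1), since the sheaf on the blow-up is unobstructed. On $H^2(X,\mathfrak a)=H^2(X,\operatorname{ad}P)$, the cosection is the Serre duality pairing with $\xi\otimes\omega\ne0$. So it is non-zero.

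Being invariant, the cosection is surjective on the fixed part of the obstruction sheaf, which is the obstruction sheaf of $\mathcal Z$. By Kiem and Li [KL1, KL2], the virtual class and the virtual structure sheaf of $\mathcal Z$ therefore vanish. ∎

**4.8. Remark.** The type of $P$ in $H^2(X;\pi_1G)$ is locally constant on $\mathcal S_k$. Including its indicator functions among the insertions gives Theorem 4.6 for each topological type separately.

## References

[A+] D. Aranha, A. Khan, A. Latyntsev, H. Park and C. Ravi, *Virtual localization revisited*, arXiv:2207.01652.

[AHH] J. Alper, D. Halpern-Leistner and J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[AHR] J. Alper, J. Hall and D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).

[B+] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry and P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).

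[Ba] V. Balaji, *Principal bundles on projective varieties and the Donaldson–Uhlenbeck compactification*, J. Differential Geom. 76 (2007).

[BF] K. Behrend and B. Fantechi, *The intrinsic normal cone*, Invent. Math. 128 (1997).

[BK] C. Bu and Y.-H. Kiem, *Generalized intersection pairings on moduli spaces of vector bundles over a curve*, arXiv:2511.14647.

[Bu] C. Bu, *Proper moduli spaces of orthosymplectic complexes*, arXiv:2512.24275.

[EGA] A. Grothendieck, *Éléments de géométrie algébrique III*, Publ. Math. IHÉS 17 (1963).

[GHZ] T. Gómez, A. Fernandez Herrero and A. Zamora, *The moduli stack of principal ρ-sheaves and Gieseker–Harder–Narasimhan filtrations*, arXiv:2107.03918.

[GS] T. Gómez and I. Sols, *Moduli space of principal sheaves over projective varieties*, Ann. of Math. 161 (2005).

[HL] D. Huybrechts and M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd edn, Cambridge, 2010.

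[HP] D. Halpern-Leistner and A. Preygel, *Mapping stacks and categorical notions of properness*, Compos. Math. 159 (2023).

[Kh] A. Khan, *Intersection theory on derived stacks*, arXiv:1909.01332.

[KL1] Y.-H. Kiem and J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).

[KL2] Y.-H. Kiem and J. Li, *Localizing virtual structure sheaves by cosections*, Int. Math. Res. Not. (2020).

[KS] Y.-H. Kiem and M. Savvas, *Localizing virtual structure sheaves for almost perfect obstruction theories*, Forum Math. Sigma 8 (2020).

[Lu] J. Lurie, *Higher topos theory*, Princeton, 2009.

[MM] J. Morgan and T. Mrowka, *A note on Donaldson's polynomial invariants*, Int. Math. Res. Not. (1992).

[Mo] T. Mochizuki, *Donaldson type invariants for algebraic surfaces*, Lecture Notes in Math. 1972, Springer, 2009.

[MTT] D. Markushevich, A. Tikhomirov and G. Trautmann, *Bubble tree compactification of moduli spaces of vector bundles on surfaces*, arXiv:1110.6525.

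[MW] K. Matsuki and R. Wentworth, *Mumford–Thaddeus principle on the moduli space of vector bundles on an algebraic surface*, Internat. J. Math. 8 (1997).

[OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

[Re] Z. Reichstein, *Stability and equivariant maps*, Invent. Math. 96 (1989).

[RR] S. Ramanan and A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984).

[RS] C. Ravi and B. Sreedhar, *Virtual equivariant Grothendieck–Riemann–Roch formula*, arXiv:2009.09697.

[Sc] A. Schmitt, *Singular principal bundles over higher-dimensional manifolds and their moduli spaces*, Int. Math. Res. Not. (2002).

[Ta] T. Tajakka, *Uhlenbeck compactification as a Bridgeland moduli space*, arXiv:2007.12237.

[Te] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case*, Duke Math. J. 161 (2012).

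[Th] M. Thaddeus, *Geometric invariant theory and flips*, J. Amer. Math. Soc. 9 (1996).

[TV] B. Toën and G. Vezzosi, *Homotopical algebraic geometry II*, Mem. Amer. Math. Soc. 193 (2008).

[vB+] D. van Bree, A. Gholampour, Y. Jiang and M. Kool, *A virtual PGL_r–SL_r correspondence for projective surfaces*, arXiv:2308.02288.

[Za] O. Zariski, *Studies in equisingularity I*, Amer. J. Math. 87 (1965).
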